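\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\qt}{qt}
\DeclareMathOperator{\vqt}{vqt}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\vcd}{vcd}

\title[The number of quasi-trees in property (QT)]{The number of quasi-trees in property (QT) for 3-manifold groups and hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Han, Nguyen and Yang showed that a compact 3-manifold group without Sol or Nil summands acts on some finite product of quasi-trees with quasi-isometrically embedded orbits; this is property (QT). We prove that, up to finite index, the least possible number of factors is the virtual cohomological dimension. Thus three quasi-trees always suffice, and two suffice if no summand is closed and aspherical. We also prove that every hyperbolic group $G$, residually finite or not, has property (QT) with the optimal number $\dim\partial G+1$ of factors, and we remove residual finiteness from the corresponding theorem for relatively hyperbolic groups.
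\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
By a \emph{quasi-tree} we mean a connected graph, of arbitrary valence, that is quasi-isometric to a tree. A finitely generated group has \emph{property (QT)} if some isometric action of it on a finite product of quasi-trees has quasi-isometrically embedded orbits. Bestvina, Bromberg and Fujiwara \cite{BBF21} introduced the property and established it for mapping class groups and residually finite hyperbolic groups; see also \cite{PSZ}. Han, Nguyen and Yang \cite{HNY} decided it for 3-manifold groups, and Tao \cite{Tao} unified these results in the setting of relatively hierarchically hyperbolic groups.

The arguments of \cite{BBF21,HNY,Tao} use separability to sort a family of axes into finitely many classes, and spend one quasi-tree on each class. So they need many finite quotients, and they do not bound the number of factors by the dimension of the group. This paper addresses both points.

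Let $\qt(G)$ be the least $n$ for which $G$ has isometric actions on quasi-trees $T_1,\dots,T_n$ such that the diagonal action on $T_1\times\dots\times T_n$ has quasi-isometrically embedded orbits. It is $\infty$ if there is no such $n$. Let $\vqt(G)$ be the minimum of $\qt(G')$ over the finite index subgroups $G'\le G$. If $\vqt(G)$ is finite, then $G$ has property (QT) \cite[\S2.2]{BBF21}. A product of $n$ trees has asymptotic dimension at most $n$, so
\begin{equation}\label{eq:lower}
\asdim G\le \vqt(G)\le\qt(G).
\end{equation}

\subsection{3-manifold groups}
Let $M$ be a compact connected orientable 3-manifold. By \cite[Theorem 1.1]{HNY}, $\pi_1M$ has property (QT) exactly when no summand of its sphere-disc decomposition is a closed Sol or Nil manifold. Our main result finds the number of factors in all these cases.

\begin{thm}\label{thm:main}
Let $M$ be a compact connected orientable 3-manifold with no closed Sol or Nil summand. Then
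\[
\vqt(\pi_1M)=\asdim(\pi_1M)=\vcd(\pi_1M).
\]
This number is $0$ if $\pi_1M$ is finite, $1$ if $\pi_1M$ is infinite and virtually free, $3$ if $M$ has a closed aspherical summand, and $2$ otherwise.
\end{thm}

To our knowledge the upper bound is new even if one forgets the action. For manifolds with empty or toral boundary and no Nil summand, Mackay and Sisto \cite{MS} gave non-equivariant embeddings into products of eight trees. Hume and Sisto \cite{HS} needed three trees for graph manifolds. For graph manifolds with boundary, \cite[\S5]{MS} leaves open whether the right number is two or three.

\begin{cor}
For $M$ as in Theorem~\ref{thm:main}, the group $\pi_1M$ embeds quasi-isometrically in a product of $n$ trees if and only if $n\ge\vcd(\pi_1M)$.
\end{cor}

\begin{rem}
One cannot replace $\vqt$ by $\qt$ in Theorem~\ref{thm:main}. The group of the flat manifold with holonomy $\Z/3$ contains three conjugate nontrivial translations with sum zero. When $\Z^3$ acts on a quasi-tree, stable translation length is the absolute value of a homomorphism. It therefore vanishes on these three elements, and $\qt=\infty$.
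\end{rem}

\subsection{Hyperbolic and relatively hyperbolic groups}
Closed hyperbolic 3-manifolds are covered by a general theorem, in which no subgroup of finite index is taken.

\begin{thm}\label{thm:hyp}
Every hyperbolic group $G$ has property (QT), and $\qt(G)=\dim\partial G+1$.
\end{thm}

This is an equivariant counterpart of the embedding theorems of Buyalo--Lebedeva \cite{BL} and Buyalo--Dranishnikov--Schroeder \cite{BDS}. It removes residual finiteness from \cite[Theorem 1.1]{BBF21}. That hypothesis is a real restriction, by the recent examples in \cite{OAI,ST}. The same proof removes it from \cite[Theorem 1.5]{HNY}.

\begin{thm}\label{thm:rel}
Let $G$ be finitely generated and hyperbolic relative to a finite nonempty collection $\mathcal P$. If $\qt(P)<\infty$ for all $P\in\mathcal P$, then $G$ has property (QT), and
\[
\qt(G)\le\asdim G+\max_{P\in\mathcal P}\qt(P).
\]
\end{thm}

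We do not claim that this last bound is sharp.

Let us describe the method and its sources. Our quasi-trees are obtained by coning off all translates of some separating sets, and they are recognized by Manning's bottleneck criterion \cite{Man}. The separating sets come from a nested choice of subpaths, in the spirit of Schmidt's games \cite{Sch}. For hyperbolic groups each new set lowers by one the dimension of the set of undetected geodesics. Here we use self-similarity of the boundary much as in \cite{BL}.

For 3-manifolds we build two quasi-trees on each geometric piece and glue them along lines, following the pattern of \cite{HS}. The quasi-lines for Seifert pieces are those of \cite{HRSS,HNY}, and for cusped pieces we use the surfaces of Cooper and Futer \cite{CF}. In the closed case the Bass--Serre tree is the third factor. If there is boundary, we orient the pieces towards it and show that the third factor is not needed.

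\subsection*{Overview}
Section~\ref{sec:prelim} collects some elementary lemmas. Theorems~\ref{thm:hyp} and~\ref{thm:rel} are proved in Section~\ref{sec:hyp}. Section~\ref{sec:glue} contains the gluing construction, and Section~\ref{sec:pieces} supplies its input on the geometric pieces. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:appl}.

\section{Preliminary}\label{sec:prelim}

We write $a\preceq b$ if $a\le cb+c$ for a constant $c$ independent of the points considered. The words ``near'' and ``bounded'' refer to such constants, and the letter $c$ may change its value. We put $(t)_+=\max\{t,0\}$. Orbit maps of finitely generated groups are Lipschitz, so only lower bounds for them need proof.

\subsection{Coning off}
Let $X$ be a geodesic space and $\E$ a family of path-connected subsets. The graph $X_\E$ has vertex set $X$. Two points are adjacent if they are at distance at most $1$ or lie in a common member of $\E$. A group of isometries of $X$ that preserves $\E$ acts on $X_\E$.

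\begin{lem}\label{lem:bottle}
Suppose that any $x,y\in X$ are joined by a path $\gamma$ such that every path in $X$ from $x$ to $y$ comes within $X_\E$-distance $c$ of each point of $\gamma$. Then $X_\E$ is a quasi-tree.
\end{lem}

\begin{proof}
Each edge of $X_\E$ is realized by a path in $X$ of $X_\E$-diameter at most $1$. So every edge path from $x$ to $y$ comes within $c+1$ of each point of $\gamma$. Apply this to a geodesic $\sigma$ of $X_\E$. Subdivide $\gamma$ into an edge path and assign a nearby point of $\sigma$ to each vertex. Consecutive assigned points are at most $2c+3$ apart, so the midpoint of $\sigma$ is near $\gamma$. Hence every edge path from $x$ to $y$ passes near this midpoint, and \cite[Theorem 4.6]{Man} applies.
\end{proof}

Conversely, in a quasi-tree every path passes near each point of a uniform quasi-geodesic with the same endpoints.

\subsection{Three lemmas on paths}
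In a hyperbolic geodesic space with base point $o$, put $|x|=d(o,x)$ and let $(x|y)$ be the Gromov product. We choose $\delta>0$ so that the following hold for every base point: $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$, and points of $[o,x]$ and $[o,y]$ at the same distance $t\le(x|y)$ from $o$ are $\delta$-close.

A \emph{$t$-arc} is a path from $x$ to $y$ such that $(x|y)=t$ and $(x|z)\ge t$ for all its points $z$.

\begin{lem}\label{lem:arc}
Let $q$ lie on a path whose endpoints have Gromov product at most $t$. If $t+\delta\le t'\le|q|$, then the path contains a $t'$-arc starting at $q$.
\end{lem}

\begin{proof}
The continuous function $(q|\cdot)$ equals $|q|$ at $q$ and is at most $t+\delta$ at one endpoint. Move towards that endpoint until the value is $t'$ for the first time.
\end{proof}

Fix $r=r(\delta)\ge2\delta$ with the following standard property \cite[Ch.~10]{CDP}. If the nearest point projections $\bar x,\bar y$ of $x,y$ to a geodesic are more than $r$ apart, then $d(x,\bar x)+d(\bar x,\bar y)+d(\bar y,y)\le d(x,y)+r$. We say that an oriented geodesic $[a,b]$ \emph{follows} the pair $(x,y)$ if
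\[
d(x,a)+d(a,b)+d(b,y)\le d(x,y)+r.
\]
Then $[a,b]$ lies in the $r$-neighbourhood of $[x,y]$, and its subsegments also follow $(x,y)$.

\begin{lem}\label{lem:follow}
Given points $x=x_0,\dots,x_k=y$, cut $[x,y]$ at their projections and possibly at further points. Each resulting segment longer than $r$ follows $(x_{j-1},x_j)$ or $(x_j,x_{j-1})$ for some $j$.
\end{lem}

\begin{proof}
The segment lies between $\bar x_{j-1}$ and $\bar x_j$ for some $j$.
\end{proof}

\begin{lem}\label{lem:count}
Let $x_0,\dots,x_k$ be points and $s_0,\dots,s_k$ real numbers. Let $f_\lambda$ be maps to metric spaces, and let $I_\lambda$ be intervals such that no number lies in more than $c$ of them. Suppose that for all $\lambda$ and $j$:
\begin{itemize}
\item $d(f_\lambda x_{j-1},f_\lambda x_j)\le c$;
\item $d(f_\lambda x_j,f_\lambda x_0)\le c$ if $s_j$ is to the left of $I_\lambda$, and $d(f_\lambda x_j,f_\lambda x_k)\le c$ if $s_j$ is to the right.
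\end{itemize}
Then $\sum_\lambda\bigl(d(f_\lambda x_0,f_\lambda x_k)-3c\bigr)_+\le c^2(k+1)$.
\end{lem}

\begin{proof}
Let $a$ be the last index with $s_a$ to the left of $I_\lambda$, or $0$ if there is none. Let $b$ be the first later index with $s_b$ to the right, or $k$ if there is none. Then
$d(f_\lambda x_0,f_\lambda x_k)\le2c+c(b-a)\le 3c+c\,\#\{j:s_j\in I_\lambda\}$. Now sum over $\lambda$.
\end{proof}

\subsection{Dimension theory}
We use the following facts about separable metric spaces \cite{Eng}. The empty set has dimension $-1$.
\begin{itemize}
\item[(D1)] A countable union of closed sets of dimension at most $k$ has dimension at most $k$.
\item[(D2)] If $\Lambda$ is a subspace with $\dim\Lambda\le k$ and $k\ge0$, then any two disjoint closed sets are separated by a closed set $F$, disjoint from both, with $\dim(F\cap\Lambda)\le k-1$.
\item[(D3)] A compact space of dimension at most $k-1$ has finite closed covers of arbitrarily small mesh that split into $k$ families of pairwise disjoint sets.
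\end{itemize}

\section{Property (QT) of hyperbolic and relatively hyperbolic groups}\label{sec:hyp}

We prove Theorems~\ref{thm:hyp} and~\ref{thm:rel} together. Let $G$ be hyperbolic relative to $\mathcal P$, which may now be empty. Let $X$ be the cusped graph of \cite{GM}, that is, a Cayley graph with a combinatorial horoball attached to each peripheral coset. It is a locally finite hyperbolic metric graph with a proper $G$-action, and $\overline X=X\cup\partial X$ is compact and metrizable. We take $o=1\in G\subset X$ and fix a visual metric $\rho$ on $\partial X$, comparable to $e^{-\epsilon(\cdot|\cdot)}$. For each $w\in X$ we fix a geodesic $[o,w]$ and write $w_t$ for its point at distance $t$ from $o$.

\subsection{Walls and thick lines}
Fix $h\ge1$, and call a geodesic \emph{thick} if it stays within $h$ of $G$. A \emph{line} is a geodesic $\gamma\colon\R\to X$ that sends integers to vertices. A \emph{system} is a set $Z$ of thick lines that is closed under pointwise limits, the $G$-action, integer shifts and reversal. Let $\Lambda(Z)\subset\partial X$ be the set of endpoints of its lines.

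\begin{defn}
A \emph{wall} is a set $W\subset X$ that meets every path whose endpoints have Gromov product $0$. An oriented segment is \emph{$W$-directed} if it follows $(g,gw)$ for some $g\in G$ and $w\in W$. A line is $W$-directed if all its segments are. Let $Z(W)$ be the set of $W$-directed lines and their reverses.
\end{defn}

A convergent sequence of lines is eventually constant on each bounded interval. So if $Z$ is a system, then so is $Z\cap Z(W)$.

\begin{prop}\label{prop:wall}
Let $Z$ be a system with $\dim\Lambda(Z)\le k$, where $k\ge0$. Then there is a wall $W$ with $\dim\Lambda(Z\cap Z(W))\le k-1$.
\end{prop}

\begin{proof}
The construction uses two integers $D$ and $N$. None of the constants $c,c_1,c_2,m,m_1,m_2$ below depends on them. The integer $D$ is specified in Step 5 in terms of these constants, and $N\ge D+r$ is taken large after all other choices. Put $h_1=h+3r$ and $c_1=h_1+2\delta$. Let $\mathcal A$ be the finite set of vertices $a$ with $|a|\le D+h_1$.

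\smallskip\noindent\textbf{Step 1: separating sets.}
Cover $\partial X$ by open sets $V_1,\dots,V_m$ of $\overline X$. Take them so small that there are open sets $V_i'\supset\overline{V_i}$ in each of which any two points of $X$ have Gromov product greater than $c_1$. Let $f_i\colon\overline X\to[0,1]$ be continuous, equal to $0$ on $V_i$ and to $1$ off $V_i'$. Choose pairwise disjoint nondegenerate intervals $[s_a,s_a']\subset(0,1)$ for $a\in\mathcal A$.

By (D2), a closed set $F_{i,a}$ with $\dim(F_{i,a}\cap\Lambda(Z))\le k-1$ separates $\{f_i\le s_a\}$ from $\{f_i\ge s_a'\}$. The sets $F_a=\bigcup_iF_{i,a}$ have two properties.
\begin{itemize}
\item[(F1)] No point lies in more than $m$ of them.
\item[(F2)] Each of them meets every path in $X$ that starts outside the bounded set $X-\bigcup V_i$ and whose endpoints have Gromov product at most $c_1$.
\end{itemize}
We write $(x|F_a)\ge s$ if $(x|f)\ge s$ for some $f\in F_a\cap X$.

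\smallskip\noindent\textbf{Step 2: the wall.}
Let $t$ be a positive multiple of $N$. Say that $w$ is \emph{marked at $t$} if either $d(w_t,G)>h_1$, or there are $p\in G$ and $a\in\mathcal A$ with
\begin{equation}\label{eq:mark}
d(p,w_t)\le c_1,\qquad d(pa,w_{t-D})\le c_1,\qquad (p^{-1}w|F_a)\ge N-c_1.
\end{equation}
Let $W$ be the set of points $w$ that are marked at every such $t\le|w|-2N$.

Suppose that a path $\alpha$ misses $W$ and its endpoints have Gromov product $0$. We construct nested $jN$-arcs $\alpha_j\subset\alpha$, for all $j\ge1$, whose points are marked at $N,\dots,(j-1)N$. This will contradict the boundedness of $\alpha$. The points of $\alpha$ satisfy $|w|\ge3N$, so $\alpha_1$ exists by Lemma~\ref{lem:arc}.

Given $\alpha_j$, put $t=jN$. Since $\alpha_j$ misses $W$, its points satisfy $|w|\ge t+2N$. If $d(w_t,G)>h_1$ for all $w\in\alpha_j$, take any $(t+N)$-arc in $\alpha_j$. Otherwise choose $z\in\alpha_j$ and $p\in G$ with $d(p,z_t)\le h_1$, and put $a=p^{-1}z_{t-D}\in\mathcal A$. For $w\in\alpha_j$ and $s\le t$ we have $d(w_s,z_s)\le2\delta$. So the first two inequalities in \eqref{eq:mark} hold on all of $\alpha_j$.

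The geodesic joining the endpoints of $\alpha_j$ passes within $c_1$ of $p$, and $d(p,\alpha_j)\ge2N-h_1$. By (F2), there is $q\in\alpha_j$ with $p^{-1}q\in F_a$. Let $\alpha_{j+1}\subset\alpha_j$ be a $(t+N)$-arc starting at $q$. Its points $w$ satisfy
\[
(p^{-1}w|p^{-1}q)\ge(w|q)-|p|\ge N-h_1,
\]
so they are marked at $t$. This completes the induction, and $W$ is a wall.

\smallskip\noindent\textbf{Step 3: directed lines.}
Let $\gamma\in Z$ be $W$-directed. Given $S$, translate $\gamma$ so that $\gamma[-S,S]$ follows $(o,w)$ with $w\in W$, and put $s=|\gamma(0)|$. Then $S-r\le s\le|w|-S+r$, and $d(\gamma(t),w_{s+t})\le3r$ for $|t|\le S-r$.

If $|t|\le S-3N$ and $N$ divides $s+t$, then $w$ is marked at $s+t$. As $\gamma$ is thick, $d(w_{s+t},G)\le h_1$, so \eqref{eq:mark} holds. With $c_2=c_1+3r+\delta$ we obtain $p\in G$ and $a\in\mathcal A$ such that
\begin{equation}\label{eq:star}
d(p,\gamma(t))\le c_2,\qquad d(pa,\gamma(t-D))\le c_2,\qquad (p^{-1}\gamma(t+N)|F_a)\ge N-c_2.
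\end{equation}
The existence of such $p,a$ is invariant under translating $\gamma$ by $G$. Let $S\to\infty$ along a sequence for which $s$ is constant modulo $N$. After a shift, $\gamma$ then lies in the closed $G$-invariant set
\[
Y=\{\gamma\in Z:\ \text{for each } t\in N\Z \text{ there are } p,a \text{ satisfying \eqref{eq:star}}\}.
\]
Thus $\Lambda(Z\cap Z(W))$ is covered by the compact sets $\Lambda_u^\pm=\{\gamma(\pm\infty):\gamma\in Y,\ \gamma(0)=u\}$, where $u$ ranges over the vertices. By (D1) and invariance, it suffices to prove $\dim\Lambda_u^\pm\le k-1$ when $|u|\le h$.

\smallskip\noindent\textbf{Step 4: forward endpoints.}
Let $\Theta_0$ be the compact set of endpoints of those lines in $Z$ that pass within $c_2$ of $o$. Put $\Theta=\Theta_0\cap\bigcup_aF_a$, so that $\dim\Theta\le k-1$. If \eqref{eq:star} holds, then $p^{-1}\gamma(\infty)$ lies in $\Theta_0$ and has Gromov product at least $N-c$ with a point of $\bigcup_aF_a$. By compactness,
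\begin{equation}\label{eq:close}
\text{for each $\eta>0$ and all large $N$, \eqref{eq:star} implies }\ \rho(p^{-1}\gamma(\infty),\Theta)<\eta.
\end{equation}
If $k=0$, then $\Theta$ is empty. Hence $Y$ is empty for large $N$, and we are done. Assume from now on that $k\ge1$.

Say that a metric space has \emph{type $(s,d)$} if it is a union of $k$ subsets, in each of which every chain with steps of length at most $s$ has diameter at most $d$. We need a union rule: if $A$ has type $(s,d)$ and $B$ has type $(s',s/3)$ with $s'\le s/3$, then $A\cup B$ has type $(s',d+2s)$. To see this, merge the subsets in pairs. In a chain with steps at most $s'$, each run of points from $B$ has diameter at most $s/3$. So the points from $A$ form a chain with steps at most $s$.

Fix a positive multiple $t$ of $N$, and give $\Lambda_u^+$ the metric $e^{\epsilon t}\rho$. Let $A_p\subset\Lambda_u^+$ consist of the endpoints of those lines through $u$ that satisfy \eqref{eq:star} at $t$ with the element $p$. These sets cover $\Lambda_u^+$. The corresponding rays pass near $p$ at time $t$, so $p^{-1}\colon A_p\to(\partial X,\rho)$ is a $c$-bi-Lipschitz embedding. If $A_p$ and $A_{p'}$ are within distance $1$, then $d(p,p')\le c$. By local finiteness we can divide the sets $A_p$ into $m_1$ classes, so that sets in one class are more than $1$ apart.

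By (D3), for each $d>0$ some neighbourhood of $\Theta$ has type $(s,d)$ for some $s>0$. Combine this with \eqref{eq:close}. For each $d>0$ there is $s\in(0,1]$ such that, for all large $N$ and all $t$, the union of each class has type $(s,d)$. Now add the classes one at a time with the union rule, choosing each $d$ in terms of the previous $s$. We obtain $s_*,d_*>0$ such that, for large $N$ and all $t$, the rescaled space $\Lambda_u^+$ has type $(s_*,d_*)$.

The open $s_*/2$-neighbourhoods of the chain components then cover $\Lambda_u^+$ with multiplicity at most $k$ and $\rho$-mesh at most $(d_*+s_*)e^{-\epsilon t}$. Letting $t\to\infty$ gives $\dim\Lambda_u^+\le k-1$.

\smallskip\noindent\textbf{Step 5: backward endpoints.}
We show that $\dim\Lambda_u^-\le0$. Fix $\gamma_0\in Y$ with $\gamma_0(0)=u$, and a negative multiple $t$ of $N$. Consider the lines $\gamma\in Y$ with $\gamma(0)=u$ and $\rho(\gamma(-\infty),\gamma_0(-\infty))\le e^{\epsilon t}$. They stay $c$-close to $\gamma_0$ on $[t,0]$. So there are at most $m_2$ possibilities for the element $p$ in \eqref{eq:star}, and
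\[
(p^{-1}\gamma_0(t+N)|F_a)\ge N-c.
\]
The sets $\{f:(x|f)\ge N-c\}$ have diameter in $\overline X$ tending to $0$ as $N\to\infty$, uniformly in $x$. By (F1) and compactness, for large $N$ there are at most $m$ possibilities for $a$ once $p$ is given.

Lines with the same $p$ and $a$ pass near $pa$ at time $t-D$. Therefore the ball of radius $e^{\epsilon t}$ about $\gamma_0(-\infty)$ in $\Lambda_u^-$ is covered by $mm_2$ sets of diameter at most $ce^{\epsilon(t-D)}$. Choose $D$ so that $cmm_2e^{-\epsilon D}<1$. Then the distance from $\gamma_0(-\infty)$ omits some value in $(0,e^{\epsilon t})$ on $\Lambda_u^-$. Hence every point of $\Lambda_u^-$ has arbitrarily small clopen neighbourhoods.
\end{proof}

\begin{cor}\label{cor:walls}
Let $Z$ be the system of all thick lines, and suppose $n=\dim\Lambda(Z)$ is finite. There are walls $W_0,\dots,W_n$ and a number $L$ with the following property. If a thick segment is, for every $i$, $W_i$-directed in one of its two orientations, then its length is less than $L$.
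\end{cor}

\begin{proof}
Applying Proposition~\ref{prop:wall} $n+1$ times gives walls with $Z\cap\bigcap_iZ(W_i)=\varnothing$. If there were arbitrarily long segments as in the statement, we could translate their midpoints near $o$ and pass to a subsequence with constant orientations. The limit would be a line in this intersection.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:hyp} and~\ref{thm:rel}}
Take walls as in Corollary~\ref{cor:walls}. Let $\E_i$ consist of the horoballs and all translates of the geodesics $[o,w]$ with $w\in W_i$. Put $Q_i=X_{\E_i}$.

If $g\in G$ lies on a geodesic $[x,y]$, then every path from $x$ to $y$ meets $gW_i$. So it comes within $Q_i$-distance $1$ of $g$. Every point of $[x,y]$ is within $Q_i$-distance $1$ of such a $g$ or of an endpoint. By Lemma~\ref{lem:bottle}, $Q_i$ is a quasi-tree.

Let $x,y\in G$, and let $e(x,y)$ be the number of excursions of $[x,y]$ into horoballs that are not thick. Let $\hat d$ be the metric of the coned-off Cayley graph. We claim that
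\begin{equation}\label{eq:hat}
\hat d(x,y)\preceq e(x,y)+\sum_{i=0}^nd_{Q_i}(x,y).
\end{equation}
Cut $[x,y]$ at the ends of these excursions and at the projections of the vertices of a $Q_i$-geodesic, for each $i$. It suffices to bound the length of a resulting thick segment $J$. If $J$ is long, then for each $i$ it follows an edge of $Q_i$, by Lemma~\ref{lem:follow}. This edge does not join points at distance at most $1$. Nor does it come from a horoball, since a geodesic joining two points of a horoball has only bounded length at bounded depth \cite[\S3]{GM}. So $J$ is $W_i$-directed in some orientation for every $i$, and its length is less than $L$. This proves \eqref{eq:hat}.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Take $\mathcal P=\varnothing$ and $h=1$. Then $e=0$, $\hat d$ is the word metric, and $n\le\dim\partial G$. So \eqref{eq:hat} gives $\qt(G)\le\dim\partial G+1$. The opposite inequality follows from \eqref{eq:lower}, since $\asdim G=\dim\partial G+1$ \cite{BL}.
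\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
By \cite{Osi}, $\asdim G$ is finite. For a peripheral coset $B$, let $d_B(x,y)$ be the word distance between the nearest point projections of $x$ and $y$ to $B$. Let $\sigma_K(x,y)$ be the sum of those $d_B(x,y)$ that exceed $K$. For large $K$, the word metric satisfies $d_G\preceq\hat d+\sigma_K$ \cite[Theorem 0.1]{Sis}.

Put $\mu=\max_P\qt(P)$. There are $\mu$ quasi-trees with $G$-actions whose orbit distances have sum $\succeq\sigma_K$, for large $K$. To build the $j$th one, give each coset a copy of the $j$th quasi-tree of its peripheral group, push the projections forward by the orbit maps, and apply \cite{BBF15}. This is carried out in \cite[\S4]{MS} and \cite[\S3.2]{HNY}, and it does not use residual finiteness.

Fix such a $K$. The ends of a deep excursion into the horoball over $B$ are far apart, and they are near the projections of $x$ and $y$ to $B$. Also, a geodesic makes at most one deep excursion into each horoball. So for large $h$ we have $e(x,y)\preceq\sigma_K(x,y)$, and \eqref{eq:hat} gives $\qt(G)\le n+1+\mu$.

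It remains to check that $n+1\le\asdim G$. The union of the thick rays from a given vertex is quasiconvex. A neighbourhood of it is a proper hyperbolic graph that embeds coarsely in $G$. Every proper geodesic hyperbolic space $U$ satisfies $\dim\partial U+1\le\asdim U$ \cite[Theorem 10.1.2]{BS}. Now apply (D1).
\end{proof}

\section{Gluing quasi-trees along tori}\label{sec:glue}

In this section $M$ is a compact connected orientable 3-manifold made of \emph{pieces}, glued along boundary tori by affine maps. No piece is glued to itself. Each piece is either a product $F\times S^1$, where $F$ is a compact orientable hyperbolic surface with nonempty geodesic boundary, or a cusped hyperbolic manifold with its cusps truncated.

Put $G=\pi_1M$. Let $X$ be the universal cover, with an invariant length metric, and let $T$ be the Bass--Serre tree. Each vertex $v$ of $T$ corresponds to a \emph{block} $X_v$, which covers a piece. The boundary components of blocks are called \emph{planes}. We assume that paths are piecewise linear, as we may after a small perturbation.

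We choose one boundary torus of each piece as its \emph{exit}. If $M$ is closed, the choice is arbitrary. Otherwise, take a spanning tree of the dual graph, rooted at a piece that meets $\partial M$. The exit of the root is a component of $\partial M$, and the exit of any other piece is the torus leading to its parent. The planes of $X_v$ that cover the chosen torus are the \emph{exits of $v$}.

\subsection{Layers}
A nonzero homomorphism from the fundamental group of a torus to $\Z$ determines an affine function $\phi_P$ on each plane $P$ over it, up to an additive constant. We call its level sets \emph{level lines}.

\begin{defn}
A \emph{layer} consists of such a homomorphism for each torus, together with a $G$-equivariant choice of families $\E_v$ of path-connected subsets of the blocks $X_v$. Writing $Q_v=(X_v)_{\E_v}$ and $d_v$ for its metric, we require the following.
\begin{itemize}
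\item[(L1)] $Q_v$ is a quasi-tree.
\item[(L2)] For each plane $P\subset X_v$, the level lines of $\phi_P$ belong to $\E_v$, and $|\phi_P(x)-\phi_P(y)|\preceq d_v(x,y)$ for $x,y\in P$.
\item[(L3)] Each edge of $T$ has an endpoint $v$ with \emph{bounded projections}. This means that in $Q_v$ the nearest point projection of any plane to any other has uniformly bounded diameter.
\end{itemize}
\end{defn}

By (L2), each plane is a quasi-line in $Q_v$. Let $\alpha$ be a path in $X_v$ with endpoints in $P$. We say that $\alpha$ \emph{straddles} $t$ if $t$ lies between the values of $\phi_P$ at its endpoints. In this case (L1) shows that some $q\in\alpha$ is within $d_v$-distance $A_0$ of the level line $\phi_P^{-1}(t)$, for a uniform constant $A_0$.

We call $v$ \emph{tight} if, for a suitable $A_0$, the following also holds. Whenever $P$ is not an exit of $v$, the point $q$ can be chosen on no non-exit plane other than $P$.

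For adjacent vertices $u,v$ with common plane $P$, let $\kappa_{vu}\colon X_u\to P\subset X_v$ be a nearest point projection in $Q_u$. For general $u,v$, compose these maps along the geodesic in $T$. For $x\in X$ choose a vertex $\tau(x)$ whose block contains $x$, and put $p_v(x)=\kappa_{v\tau(x)}(x)$. This does not depend on the choice of $\tau(x)$.

Each single projection is coarsely Lipschitz from $d_u$ to $d_v$, by (L1) and (L2). By (L3), $\kappa_{vu}$ has bounded image when $d_T(u,v)=3$. This gives two facts.
\begin{itemize}
\item[(P1)] The maps $\kappa_{vu}$ are uniformly coarsely Lipschitz.
\item[(P2)] The map $p_v$ is coarsely constant on the union of the blocks in any one component of $T-B(v,2)$, where $B(v,2)$ is the closed ball.
\end{itemize}

Given $x,y\in X$, let $v_0,\dots,v_n$ be the geodesic from $\tau(x)$ to $\tau(y)$, and put $P_l=X_{v_{l-1}}\cap X_{v_l}$. Call an interior vertex $v_l$ \emph{exit-free} if neither $P_l$ nor $P_{l+1}$ is an exit of $v_l$. Let $b(x,y)$ be the number of tight exit-free vertices.

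\begin{prop}\label{prop:glue}
For each layer there are a $G$-invariant family $\E$ and a constant $c$ such that $Q=X_\E$ is a quasi-tree and
\[
b(x,y)+\sum_{l=0}^n\bigl(d_{v_l}(p_{v_l}x,p_{v_l}y)-c\bigr)_+\preceq d_Q(x,y).
\]
\end{prop}

\begin{proof}
Fix $A\ge A_0+3$. A \emph{thread} is a concatenation $\beta_1\cdots\beta_k$ of paths, possibly constant, with these properties:
\begin{itemize}
\item $\beta_j\subset X_{u_j}$, where $u_1,\dots,u_k$ is a geodesic in $T$;
\item $\beta_j$ has $d_{u_j}$-diameter at most $A$;
\item no interior vertex of this geodesic is both tight and exit-free.
\end{itemize}
Let $\E$ be the family of threads. After rescaling $X$ and enlarging $A$, any two points at distance at most $1$ lie on a thread. Points that are near in some $Q_v$ are near in $Q$.

At most five of the paths $\beta_j$ lie in blocks within distance $2$ of a given vertex $v$. So by (P1) and (P2), the image of a thread under $p_v$ has uniformly bounded diameter.

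\smallskip\noindent\textbf{The distance estimate.}
Let $x=x_0,\dots,x_k=y$ be a geodesic in $Q$, and let $v_{s_j}$ be the projection of $\tau(x_j)$ to the geodesic $v_0,\dots,v_n$. Lemma~\ref{lem:count}, with the maps $p_{v_l}$ and the intervals $[l-2,l+2]$, bounds the sum.

If $v_l$ is tight and exit-free, then some $s_j$ lies in $[l-1,l+1]$. Otherwise a single thread would pass through the blocks of $v_{l-1}$, $v_l$ and $v_{l+1}$. Hence $b(x,y)\le3(k+1)$.

\begin{claim}
Let $P$ be a plane between two blocks, and let $\alpha$ be a path in $X$ with endpoints in $P$ that straddles $t$. Then a thread joins $\phi_P^{-1}(t)$ to a point of $\alpha$.
\end{claim}

Passing to a subpath, assume that $\alpha$ lies on one side of $P$. Let $X_v$ be the adjacent block on that side and $X_u$ the other one. We find a thread that begins with a constant path in $X_u$, by induction on the number of blocks whose interior $\alpha$ meets.

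Replace each excursion of $\alpha$ out of $X_v$ by the straight segment joining its endpoints. The new path lies in $X_v$ and has a point $q$ within $A_0$ of $\phi_P^{-1}(t)$. If $v$ is tight and $P$ is not an exit of $v$, choose $q$ as in the definition of tightness. Join the level line to $q$ by a path $\beta\subset X_v$ of $d_v$-diameter at most $A_0+2$. If $q\in\alpha$, we are done.

Otherwise $q$ lies on a new segment in a plane $P'\ne P$, and the corresponding excursion straddles $\phi_{P'}(q)$. By induction there is a thread to this excursion that begins with a constant path at a point $q'\in X_v$ on the level line of $q$. Replace this constant path by $\beta$, followed by the level line from $q$ to $q'$. Then prefix a constant path in $X_u$. If $v$ is tight, one of $P,P'$ is an exit of $v$. So the result is a thread, and the claim is proved.

\smallskip\noindent\textbf{The bottleneck property.}
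Put $z_l=p_{v_l}(x)$ for $0\le l\le n$, and $z_{n+1}=y$. Join $z_l$ to $z_{l+1}$ by a path $\gamma_l\subset X_{v_l}$ that realizes a $Q_{v_l}$-geodesic. Let $\gamma=\gamma_0\cdots\gamma_n$, and let $\alpha$ be any path from $x$ to $y$.

We first show that $\alpha$ passes near $z_l$ in $Q$, for $1\le l\le n$. For $j<l$, the map $p_{v_{j+1}}$ sends $\gamma_j$ near $z_{j+1}$. So by (P1), $p_{v_l}$ sends $\gamma'=\gamma_0\cdots\gamma_{l-1}$ near $z_l$. The path $\alpha$ meets $P_l$ at a point $z'$. Fix a large constant $B$. If $\phi_{P_l}(z')$ is within $B$ of $\phi_{P_l}(z_l)$, then $z'$ is near $z_l$.

Otherwise, consider the path that runs back along $\gamma'$ from $z_l$ to $x$ and then along $\alpha$ to $z'$. It straddles one of the levels $t=\phi_{P_l}(z_l)\pm B$. By the claim, a thread joins this level line to a point $q$ of the path. Then $p_{v_l}(q)$ is near the level line, with a bound independent of $B$. For large $B$ this excludes $q\in\gamma'$. So $q\in\alpha$, and $q$ is near $z_l$ in $Q$.

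Now let $z\in\gamma_l$. By the previous step, a subpath of $\alpha$ can be extended by two paths of bounded $Q$-diameter to a path $\alpha'$ from $z_l$ to $z_{l+1}$. Replace its excursions out of $X_{v_l}$ by straight segments. By (L1) the new path has a point $q$ near $z$. Either $q\in\alpha'$, or the claim joins the level line of $q$ to $\alpha'$ by a thread. In both cases $\alpha$ passes near $z$ in $Q$. By Lemma~\ref{lem:bottle}, $Q$ is a quasi-tree.
\end{proof}

\subsection{Two layers}
We distinguish two layers by superscripts. They are \emph{complementary} if $\phi^1$ and $\phi^2$ are independent on each torus, and the path metric of each block satisfies
\begin{equation}\label{eq:compl}
d_{X_v}\preceq d_v^1+d_v^2.
\end{equation}

\begin{prop}\label{prop:two}
If $M$ has two complementary layers, then $\qt(G)\le3$. If moreover $\partial M\ne\varnothing$ and every vertex is tight in at least one layer, then $\qt(G)\le2$.
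\end{prop}

\begin{proof}
Let $Q^1,Q^2$ be given by Proposition~\ref{prop:glue}. Given $x,y$, put $y_0=x$ and $y_{n+1}=y$. For $1\le l\le n$ choose $y_l\in P_l$ on the $\phi^i$-level line of $p^i_{v_l}(x)$ for both $i$.

For $l<n$, the point $p^i_{v_{l+1}}(x)$ is a point of $P_{l+1}$ nearest to $p^i_{v_l}(x)$, and $p^i_{v_l}(y)\in P_{l+1}$. Hence
\[
d^i_{v_l}(y_l,y_{l+1})\le d^i_{v_l}(p^i_{v_l}x,p^i_{v_l}y)+2.
\]
This also holds for $l=n$. Summing over $l$ and using \eqref{eq:compl} gives
\[
d_X(x,y)\preceq n+d_{Q^1}(x,y)+d_{Q^2}(x,y).
\]
So the action on $Q^1\times Q^2\times T$ has quasi-isometrically embedded orbits.

Suppose that $\partial M\ne\varnothing$, and let $\nu$ be the number of pieces. We claim that among any $2\nu+1$ consecutive interior vertices $v_l$, one is exit-free. Suppose not. By symmetry, assume that the middle vertex $v_l$ has $P_{l+1}$ as an exit. This plane leads to the parent piece and is not an exit of $v_{l+1}$. So $P_{l+2}$ is an exit of $v_{l+1}$, and so on. We obtain $\nu$ successive steps towards the root, which is impossible.

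If each vertex is tight in some layer, it follows that $n\preceq b^1(x,y)+b^2(x,y)\preceq d_{Q^1}(x,y)+d_{Q^2}(x,y)$. So the factor $T$ can be omitted.
\end{proof}

\section{Layers on the geometric pieces}\label{sec:pieces}

We now fix one piece, its exit, and independent homomorphisms $\phi^1,\phi^2$ on each of its boundary tori. We construct families $\E^1,\E^2$ in a block over it, invariant under the group of the piece. The metrics of the resulting graphs are denoted $d^1,d^2$.

\subsection{Seifert pieces}

\begin{prop}\label{prop:seifert}
Suppose that the piece is $F\times S^1$ and that $\phi^2$ vanishes on the fibre in each boundary torus. Then there are families $\E^1,\E^2$ satisfying \emph{(L1)}, \emph{(L2)} and \eqref{eq:compl}. The second is tight and has bounded projections.
\end{prop}

\begin{proof}
The block is $\widetilde F\times\R$. Let $\E^2$ consist of the fibres. The resulting graph is quasi-isometric to the quasi-tree $\widetilde F$, and the planes correspond to the boundary geodesics. This gives (L1), (L2) and bounded projections.

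For tightness, join each non-exit boundary curve of $F$ to the exit by a properly embedded arc. The lifts of these arcs, multiplied by $\R$, are separating strips of bounded $d^2$-diameter. Each strip meets exactly one non-exit plane, and the strips cut such a plane $P$ at regular intervals. A path that straddles $t$ either has an endpoint near $\phi_P^{-1}(t)$ or crosses a strip near this line.

For $\E^1$ we use the quasimorphisms of \cite{BG}. Let $f$ be the fibre, of length $1$. Choose a smooth 1-form $\omega$ on $F$ whose integral over each boundary curve $\beta$ is $\phi^1(\beta)/\phi^1(f)$. Fix $q_0\in\widetilde F$ and put $\Psi(q,s)=s+\int_{[q_0,q]}\omega$. Geodesic triangles have area at most $\pi$, so Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\Psi(q',s')-\Psi(q,s)=s'-s+\int_{[q,q']}\omega+O(1).
\end{equation}
The main term on the right is invariant under the group of the piece. So $\Psi$ has bounded oscillation on every translate of one of its level sets. These level sets are graphs over $\widetilde F$, hence path-connected. On each plane $P$, up to a constant and a bounded error, $\Psi$ is a nonzero multiple of $\phi_P^1$.

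Let $\E^1$ consist of all these translates and the level lines of $\phi^1$. Then $\Psi$ is a quasi-isometry from the resulting graph to $\R$, which gives (L1) and (L2). Finally, \eqref{eq:stokes} bounds $|s'-s|$ linearly in terms of $d^1$ and $d^2$. This gives \eqref{eq:compl}.
\end{proof}

\subsection{Hyperbolic pieces}

\begin{prop}\label{prop:cusped}
If the piece is hyperbolic and suitably truncated, there are families $\E^1,\E^2$ satisfying \emph{(L1)}, \emph{(L2)} and \eqref{eq:compl}. Both have bounded projections, and the first is tight.
\end{prop}

The proof occupies the rest of this section. Let $\Gamma$ be the group of the piece. Let $\Omega_0\subset\HH^3$ be the complement of an invariant family of open horoballs at mutual distance at least $3$. We use the following result.

\begin{thm}[Cooper--Futer {\cite[Theorem 1.2]{CF}}]\label{thm:CF}
Fix a slope on a cusp of a finite volume hyperbolic 3-manifold. Any two geodesic planes at positive distance in $\HH^3$ are separated by an embedded lift of an immersed cusped quasi-Fuchsian surface, all of whose peripheral loops are multiples of that slope.
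\end{thm}

Apply this to the slope $\ker\phi^1$ on the exit. Given a unit vector based in $\Omega_0$, separate the two planes orthogonal to its geodesic at distances $\pm\frac12$. The convex hull of the limit circle of the surface lies between these planes and separates the half-spaces beyond them. For all nearby vectors it does the same for the planes at distances $\pm1$. By compactness we obtain a $\Gamma$-invariant family $\mathcal C$ of such \emph{hulls}, with finitely many orbits, that has the following property.
\begin{itemize}
\item[(C1)] If $z\in[x,y]\cap\Omega_0$ is more than $1$ away from $x$ and $y$, then some hull separates $x$ from $y$ and passes within $1$ of $z$.
\end{itemize}
By geometric finiteness, the stabilizer of a hull acts cocompactly on the part of the hull within any given distance of $\Omega_0$. So $\mathcal C$ is locally finite, and after shrinking the horoballs we have:
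\begin{itemize}
\item[(C2)] A hull meets a closed horoball only if it has a cusp there. In particular, hulls miss the non-exit horospheres.
\end{itemize}
Let $\Omega$ be the complement of the shrunken open horoballs. This is our block, and its planes are the horospheres. Segments $[x,y]$ and distances $d$ are taken in $\HH^3$.

For a horosphere $P$, use the upper half-space model in which its horoball $B_P$ is the region above height $1$. \emph{Depth} in $B_P$ is the logarithm of the height; it is concave along geodesics. Let $\pi_P$ be the vertical projection to $P$, and put $\Phi_P^i=\phi_P^i\circ\pi_P$. The \emph{thick length} $\ell(\sigma)$ of a segment $\sigma$ is the length of $\sigma\cap\Omega$. We use three elementary facts.
\begin{itemize}
\item[(H1)] If a segment has depth at most $s\ge0$ in $B_P$, its image under $\pi_P$ has diameter at most $2e^s$. So the other horoballs have images of diameter at most $2$. If $x,y\in\Omega$ and $[x,y]$ meets $B_P$, then it enters within $2$ of $\pi_Px$ and leaves within $2$ of $\pi_Py$.
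\item[(H2)] A segment $\sigma$ meets at most $\ell(\sigma)+1$ horoballs, and has bounded length at bounded depth in each. Hence $\ell(\sigma')\preceq\ell(\sigma)$ if $\sigma'$ lies in a bounded neighbourhood of $\sigma$.
\item[(H3)] Each $\Phi_P^1$ has uniformly bounded oscillation on each hull. If a hull has a cusp at $B_P$, then along its limit circle $\Phi_P^2$ tends to $+\infty$ on one side of that cusp and to $-\infty$ on the other.
\end{itemize}
For (H3), note that at such a cusp the hull lies over a strip that is invariant under a translation in $\ker\phi^1$. For the other horospheres use (C2) and (H1).

The \emph{standard path} between $x,y\in\Omega$ is obtained from $[x,y]$ by replacing each excursion into a horoball with the straight segment in its horosphere.

\begin{lem}\label{lem:crit}
Fix $i\in\{1,2\}$. Let $\E$ be an invariant family of path-connected subsets of $\Omega$ that contains the level lines of $\phi^i$. Assume that:
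\begin{enumerate}
\item the functions $\Phi^i_P$ have uniformly bounded oscillation on the members of $\E$;
\item if $x,y\in\Omega$ and $z\in[x,y]\cap\Omega$, then every path in $\Omega$ from $x$ to $y$ passes near $z$ in $\Omega_\E$.
\end{enumerate}
Then $\E$ satisfies \emph{(L1)} and \emph{(L2)} and has bounded projections. Moreover, for some $c$,
\begin{equation}\label{eq:cusps}
\sum_P\bigl(|\Phi^i_P(x)-\Phi^i_P(y)|-c\bigr)_+\preceq d_{\Omega_\E}(x,y).
\end{equation}
\end{lem}

\begin{proof}
By (1), the functions $\Phi_P^i$ are uniformly coarsely Lipschitz on $\Omega_\E$. This gives (L2).

For (L1) we apply Lemma~\ref{lem:bottle} to standard paths. Let $\alpha$ join $x$ to $y$. By (2) we need only consider a point $z$ on a straight segment in some $P$, at which $\phi^i_P$ is far from its values at both ends of the segment. By (H1) there is $q\in\alpha$ with $\Phi_P^i(q)=\phi_P^i(z)$, and $[x,q]$ leaves $B_P$ at a point $z'$ near $\pi_Pq$. Then $z'$ is near $z$ in $\Omega_\E$. Now apply (2) to $z'$ and the part of $\alpha$ from $x$ to $q$.

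Suppose that the projection of a plane $P'\neq P$ to $P$ in $\Omega_\E$ had large diameter. Then two points of $P$ with very different values of $\phi^i_P$ would be near $P'$. This is impossible, because $\Phi_P^i$ has bounded oscillation on $P'$.

In \eqref{eq:cusps}, only horoballs that meet $[x,y]$ contribute, by (H1). For these, let $I_P$ be the set of points of $[x,y]$ within $1$ of $B_P$. The intervals $I_P$ are disjoint, and $B_P$ projects into $I_P$. If the projection of $u$ to $[x,y]$ precedes $I_P$, then $[x,u]$ misses $B_P$, so $\pi_Pu$ is near $\pi_Px$. The same holds at the other end. Apply Lemma~\ref{lem:count} to a geodesic of $\Omega_\E$.
\end{proof}

\subsubsection{The first family}
For each hull $C$ choose, equivariantly, a path-connected set $\widehat C\subset\Omega$ that contains $C\cap\Omega$ and on which the stabilizer of $C$ acts cocompactly. Let $\E^1$ consist of these sets and the level lines of $\phi^1$.

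\begin{lem}\label{lem:first}
The family $\E^1$ satisfies the hypotheses of Lemma~\ref{lem:crit} and is tight.
\end{lem}

\begin{proof}
Hypothesis (1) follows from (H1) and (H3). For (2), move from $z$ along $[x,y]$ in the direction of decreasing depth. Within a bounded distance we reach an endpoint or $\Omega_0$. So by (C1), either $z$ is near an endpoint, or the path crosses a hull that passes near $z$. This proves (2), and shows that the nearby point of the path can be taken to be an endpoint or a point of a hull.

For tightness, let $\alpha$ have endpoints in $P$ and straddle $t$. Let $a$ be its initial point. By (H1) there is $q\in\alpha$, on no horosphere other than $P$, with $\Phi_P^1(q)$ near $t$. If $\pi_Pq$ is within $2$ of $a$, then $a$ is the required point. Otherwise $[a,q]$ leaves $B_P$ at a point $z$ near $\pi_Pq$, and $z$ is $d^1$-near the level line. Some point of $\alpha$ between $a$ and $q$ is then $d^1$-near $z$ and is $a$, $q$, or a point of a hull. By (C2), it lies on no non-exit horosphere other than $P$.
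\end{proof}

\subsubsection{The second family}
The members of $\E^2$ must not run along a hull for a large thick length. The next lemma lets us step away from the hulls while controlling $\Phi^2$. Put $R=2r+10\delta$.

\begin{lem}\label{lem:step}
There is $K_0$ with the following property. Let $z\in\Omega$, and let $\alpha\subset\Omega$ be a path from $x$ to $y$ with $d(z,[x,y])\le2\delta$ and $d(z,\alpha)>K_0$. Then there are $q\in\alpha$ and $z'\in[z,q]\cap\Omega$ such that:
\begin{itemize}
\item[(a)] $d(z,z')\ge R$, and no hull comes within $R$ of both $z$ and $z'$;
\item[(b)] $\ell([z,z'])\le K_0$, and $|\Phi_P^2(z)-\Phi^2_P(z')|\le K_0$ for all $P$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that $(z_n,\alpha_n)$ is a counterexample for $K_0=n$. After translating and passing to a subsequence, $z_n\to z$ and $\alpha_n$ converges in the closed ball to a continuum $\Sigma\subset S^2$. The endpoints of $\alpha_n$ have distinct limits, so $\Sigma$ is not a point. Let $C_1,\dots,C_m$ be the hulls within $R+1$ of $z$, and let $\Lambda_1,\dots,\Lambda_m$ be their limit circles.

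\emph{Case 1: $\Sigma\not\subset\bigcup\Lambda_j$.} The difference is a nonempty open subset of $\Sigma$, so it is uncountable and contains a non-parabolic point $\xi$. The ray $[z,\xi)$ returns to the interior of $\Omega$ at arbitrarily late times, and it diverges from each $C_j$. Choose a point $z''$ on it, in the interior of $\Omega$, more than $R+1$ away from $z$ and from all $C_j$. Take $q_n\in\alpha_n$ tending to $\xi$, and $z_n'\in[z_n,q_n]$ tending to $z''$. Then (a) holds for large $n$. So does (b), because $d(z_n,z_n')$ is bounded. This is a contradiction.

\emph{Case 2: $\Sigma\subset\bigcup\Lambda_j$.} By Baire's theorem, some nonempty open subset of $\Sigma$ lies in a single circle $\Lambda_j$. Take subpaths $\alpha_n'\subset\alpha_n$ that run from near a point of this subset to the boundary of a small fixed Euclidean ball about it. A subsequence converges to a nondegenerate arc $\Sigma'\subset\Lambda_j$. The interior of $\Sigma'$ contains a cusp $\xi$ of $C_j$, with horosphere $P$, say.

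By (H3) there is an arc $\Sigma''$ about $\xi$, in the interior of $\Sigma'$, such that $\Phi_P^2-\Phi_P^2(z)$ is positive on one component of $\Sigma''-\{\xi\}$ and negative on the other. Choose a continuous function $\chi$ on the closed ball that is injective on $\Sigma'$ and maps $\Sigma''$ onto $[-1,1]$. For large $n$, the path $\alpha_n'$ has a subpath from $\{\chi=-1\}$ to $\{\chi=1\}$ on which $|\chi|\le1$. These subpaths accumulate only in $\Sigma''$, and their endpoints tend to those of $\Sigma''$. So they contain points $q_n$ with $\Phi_P^2(q_n)=\Phi_P^2(z)$.

As $\Phi_P^2$ is continuous on the closed ball away from $\xi$, we must have $q_n\to\xi$. The points $q_n$ lie outside $B_P$, so $|\Phi_P^1(q_n)|\to\infty$. Let $z_n'$ be the point where $[z_n,q_n]$ leaves $B_P$; it is within $2$ of $\pi_Pq_n$. The segment $[z_n,z_n']$ consists of a part of bounded length followed by one excursion into $B_P$. By (H1), (b) holds for large $n$. By (H3), $\Phi_P^1$ is bounded on each of $C_1,\dots,C_m$, so the distance from $z_n'$ to them tends to infinity. Thus (a) holds for large $n$, again a contradiction.
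\end{proof}

Call a pair $(z,q)$ of points of $\Omega$ \emph{$K$-admissible} if:
\begin{itemize}
\item[(A1)] $|\Phi_P^2(z)-\Phi_P^2(q)|\le K$ for all $P$;
\item[(A2)] every subsegment of $[z,q]$ that lies within $2r$ of one hull has thick length at most $K$.
\end{itemize}

\begin{lem}\label{lem:adm}
There is $K$ with the following property. If $x,y\in\Omega$ and $z_0\in[x,y]\cap\Omega$, then every path $\alpha\subset\Omega$ from $x$ to $y$ contains a point $q$ such that $(z_0,q)$ is $K$-admissible.
\end{lem}

\begin{proof}
Take $z_0$ as base point. We construct points $z_j\in\Omega$ and nested $t_j$-arcs $\alpha_j$, starting with $t_0=0$ and $\alpha_0=\alpha$. The point $z_j$ will be $\delta$-close to the point at distance $t_j$ on the geodesic from $z_0$ to the initial point of $\alpha_j$. Then the geodesic joining the endpoints of $\alpha_j$ passes within $2\delta$ of $z_j$. So does $[z_0,q]$, at distance $t_j$ from $z_0$, for each $q\in\alpha_j$.

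If $d(z_j,\alpha_j)\le K_0$, we stop. Otherwise Lemma~\ref{lem:step} gives $q\in\alpha_j$ and $z_{j+1}=z'$. Since $d(z_j,z_{j+1})\ge R$, thinness of the triangle $z_0z_jq$ shows that $z_{j+1}$ is $\delta$-close to a point of $[z_0,q]$. The distance $t_{j+1}$ of this point from $z_0$ is at least $t_j+R-3\delta$. Let $\alpha_{j+1}\subset\alpha_j$ be a $t_{j+1}$-arc starting at $q$.

As $\alpha$ is bounded, we stop at some $n$, with a point $q\in\alpha_n$ within $K_0$ of $z_n$. The segment $[z_0,q]$ contains, in order, points $\bar z_j$ that are $2\delta$-close to the $z_j$.

Fix $P$. By concavity of depth, one of $[z_0,\bar z_j]$ and $[\bar z_j,q]$ has depth at most $2\delta$ in $B_P$. So by (H1), $\pi_Pz_j$ is near $\pi_Pz_0$ or near $\pi_Pq$. Some two consecutive terms of the sequence $z_0,\dots,z_n,q$ therefore project near $\pi_Pz_0$ and $\pi_Pq$ respectively. The values of $\Phi_P^2$ on consecutive terms differ by a bounded amount, by (b) and because $d(z_n,q)\le K_0$. This gives (A1).

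By (a), a subsegment within $2r$ of a hull contains at most one of the points $\bar z_j$. So it lies in two consecutive parts of the subdivision of $[z_0,q]$ by these points. Each part has bounded thick length, by (b) and (H2). This gives (A2).
\end{proof}

Let $\E^2$ consist of the level lines of $\phi^2$ and the standard paths of $K$-admissible pairs. By (H1), the image under $\pi_P$ of the standard path from $z$ to $q$ stays near the straight segment from $\pi_Pz$ to $\pi_Pq$. So (A1) gives hypothesis (1) of Lemma~\ref{lem:crit}, and Lemma~\ref{lem:adm} gives hypothesis (2).

\begin{proof}[Proof of Proposition~\ref{prop:cusped}]
Only \eqref{eq:compl} remains. For $i=1,2$, we can join $x$ to $y$ by a chain with $\preceq d^i(x,y)$ steps, each of one of three kinds:
\begin{itemize}
\item a step of bounded length;
\item a step between two points of one horosphere;
\item a step between two points of one hull if $i=1$, or of one segment $[z,q]$ with $(z,q)$ admissible if $i=2$.
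\end{itemize}
Cut $[x,y]$ at the projections of the points of both chains. Let $J$ be a resulting segment of length greater than $r$. By Lemma~\ref{lem:follow}, it follows a step of each chain. If either step is of the first or second kind, then $\ell(J)$ is bounded by (H2).

Otherwise $J$ lies within $r$ of a hull $C$ and of an admissible segment $[z,q]$. By convexity, $J$ lies within $r$ of a subsegment of $[z,q]$ that stays within $2r$ of $C$. So $\ell(J)$ is bounded by (A2) and (H2). It follows that $\ell([x,y])\preceq d^1(x,y)+d^2(x,y)$.

Since $\phi^1$ and $\phi^2$ are independent, (H1) and (H2) show that the length of the standard path is
\[
\preceq\ \ell([x,y])+\sum_{i=1,2}\sum_P\bigl(|\Phi_P^i(x)-\Phi_P^i(y)|-c\bigr)_+ .
\]
Together with \eqref{eq:cusps}, this proves \eqref{eq:compl}.
\end{proof}

\section{Applications: the number of quasi-trees for 3-manifold groups}\label{sec:appl}

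We now assemble the proof of Theorem~\ref{thm:main}. Note that $\qt$ and $\vqt$ do not increase on passing to a finitely generated undistorted subgroup. We use geometrization and its standard consequences as presented in \cite{AFW}.

\subsection{Manifolds with empty or toral boundary}

\begin{prop}\label{prop:toral}
Let $M$ be compact, orientable and irreducible, with empty or incompressible toral boundary. Suppose that $M$ is not a closed Sol or Nil manifold. Then $\vqt(\pi_1M)\le3$, and $\vqt(\pi_1M)\le2$ if $\partial M\ne\varnothing$.
\end{prop}

\begin{proof}
If $M$ is closed and hyperbolic, apply Theorem~\ref{thm:hyp}. If $M$ is Seifert fibred with boundary, then $\pi_1M$ is virtually the product of a free group and $\Z$. If $M$ is spherical or flat, then $\pi_1M$ is finite or virtually $\Z^3$.

In the other closed Seifert cases, a finite index subgroup is a central extension of a closed hyperbolic surface group $\pi_1S$ by $\Z$. It acts on a quasi-line $L$ so that the diagonal action on $\pi_1S\times L$ is metrically proper and cobounded; see \cite[Corollary 4.3]{HRSS} and the proof of \cite[Proposition 8.1]{HNY}. Since $\qt(\pi_1S)=2$, three quasi-trees suffice.

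In all remaining cases $M$ has a finite cover of the form considered in Section~\ref{sec:glue}, in which the dual graph is bipartite and adjacent Seifert pieces have non-parallel fibres \cite{AFW,Hem}. Let $\mathcal V_1,\mathcal V_2$ be the two classes of pieces. On each torus choose independent homomorphisms $\phi^1,\phi^2$ subject to one rule: $\phi^{3-i}$ vanishes on the fibre of an adjacent Seifert piece in $\mathcal V_i$. This is possible because adjacent fibres are not parallel.

Apply Proposition~\ref{prop:cusped} to the hyperbolic pieces. Apply Proposition~\ref{prop:seifert} to the Seifert pieces, exchanging the two indices for those in $\mathcal V_2$. In layer $i$, only Seifert pieces in $\mathcal V_i$ can fail to have bounded projections. No two of these are adjacent, so (L3) holds. The two layers are complementary, and each vertex is tight in one of them. Proposition~\ref{prop:two} finishes the proof.
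\end{proof}

\subsection{Manifolds with boundary of higher genus}

\begin{prop}\label{prop:genus}
Let $M$ be compact, orientable and irreducible, with incompressible boundary. If some boundary component has genus at least $2$, then $\vqt(\pi_1M)\le2$.
\end{prop}

\begin{proof}
Let $S$ be the union of the boundary components of genus at least $2$. Let $M'$ be the exterior of a homotopically nontrivial knot in $M$. Then $M'$ is irreducible and $S$ is incompressible in it. So $M^+=M\cup_SM'$ is irreducible with nonempty toral boundary. This boundary is incompressible, since $M^+$ is not a solid torus.

The inclusion $M'\to M$ defines a retraction $M^+\to M$. Hence $\pi_1M$ is undistorted in $\pi_1M^+$, and Proposition~\ref{prop:toral} applies.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the sphere-disc decomposition, $G=\pi_1M$ is the free product of a free group and nontrivial groups $G_j=\pi_1M_j$, where $M_j$ is irreducible with empty or incompressible boundary. The number $\vcd G_j$ is $0$ if $M_j$ is spherical, $3$ if $M_j$ is closed and aspherical, and $2$ if $M_j$ has boundary. This gives the listed values of $n=\vcd G$.

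The group $G$ virtually has a finite classifying space, so $n\le\asdim G$ \cite{Dra}. By \eqref{eq:lower}, it remains to prove $\vqt(G)\le n$. We may assume that $G$ is infinite, so that $n\ge1$.

By Propositions~\ref{prop:toral} and~\ref{prop:genus}, each $G_j$ has a normal subgroup $G_j'$ of finite index with $\qt(G_j')\le n$. The kernel of the natural map $G\to\prod_jG_j/G_j'$ has finite index. By the Kurosh theorem it is a free product of finitely many copies of the $G_j'$ and a finitely generated free group. It therefore suffices to show that $\qt(A),\qt(B)\le n$ implies $\qt(A*B)\le n$.

For each $i\le n$, take a copy of the $i$th quasi-tree of $A$ or $B$ for each coset of that factor. Join orbit points in these copies by edges, in the pattern of the Bass--Serre tree. The result is a quasi-tree with an action of $A*B$. The displacement of the base point by an element is at least the sum of the displacements by its syllables, plus the number of syllables minus one. Summing over $i$ gives a linear lower bound in terms of word length.
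\end{proof}

\begin{thebibliography}{HRSS25}

\bibitem[AFW15]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem[BG88]{BG} J. Barge and \'E. Ghys, Surfaces et cohomologie born\'ee, \emph{Invent. Math.} 92 (1988), 509--526.

\bibitem[BBF15]{BBF15} M. Bestvina, K. Bromberg and K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, \emph{Publ. Math. IH\'ES} 122 (2015), 1--64.

\bibitem[BBF21]{BBF21} M. Bestvina, K. Bromberg and K. Fujiwara, Proper actions on finite products of quasi-trees, \emph{Ann. H. Lebesgue} 4 (2021), 685--709.

\bibitem[BDS07]{BDS} S. Buyalo, A. Dranishnikov and V. Schroeder, Embedding of hyperbolic groups into products of binary trees, \emph{Invent. Math.} 169 (2007), 153--192.

\bibitem[BL08]{BL} S. Buyalo and N. Lebedeva, Dimensions of locally and asymptotically self-similar spaces, \emph{St. Petersburg Math. J.} 19 (2008), 45--65.

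\bibitem[BS07]{BS} S. Buyalo and V. Schroeder, \emph{Elements of asymptotic geometry}, European Mathematical Society, 2007.

\bibitem[CF19]{CF} D. Cooper and D. Futer, Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds, \emph{Geom. Topol.} 23 (2019), 241--298.

\bibitem[CDP90]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[Dra09]{Dra} A. Dranishnikov, Cohomological approach to asymptotic dimension, \emph{Geom. Dedicata} 141 (2009), 59--86.

\bibitem[Eng78]{Eng} R. Engelking, \emph{Dimension theory}, North-Holland, 1978.

\bibitem[GM08]{GM} D. Groves and J. F. Manning, Dehn filling in relatively hyperbolic groups, \emph{Israel J. Math.} 168 (2008), 317--429.

\bibitem[HRSS22]{HRSS} M. Hagen, J. Russell, A. Sisto and D. Spriano, Equivariant hierarchically hyperbolic structures for 3-manifold groups via quasimorphisms, arXiv preprint, 2022.

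\bibitem[HNY25]{HNY} S. Han, H. T. Nguyen and W. Yang, Property (QT) for 3-manifold groups, \emph{Algebr. Geom. Topol.} 25 (2025), 107--159. Numbering follows arXiv:2108.03361.

\bibitem[Hem87]{Hem} J. Hempel, Residual finiteness for 3-manifolds, in \emph{Combinatorial group theory and topology}, Ann. of Math. Stud. 111 (1987), 379--396.

\bibitem[HS13]{HS} D. Hume and A. Sisto, Embedding universal covers of graph manifolds in products of trees, \emph{Proc. Amer. Math. Soc.} 141 (2013), 3337--3340.

\bibitem[MS13]{MS} J. M. Mackay and A. Sisto, Embedding relatively hyperbolic groups in products of trees, \emph{Algebr. Geom. Topol.} 13 (2013), 2261--2282.

\bibitem[Man05]{Man} J. F. Manning, Geometry of pseudocharacters, \emph{Geom. Topol.} 9 (2005), 1147--1185.

\bibitem[Ope26]{OAI} OpenAI, A torsion-free hyperbolic group that is not residually finite, preprint, September 2026, github.com/openai/math.

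\bibitem[Osi05]{Osi} D. Osin, Asymptotic dimension of relatively hyperbolic groups, \emph{Int. Math. Res. Not.} (2005), 2143--2161.

\bibitem[PSZ25]{PSZ} H. Petyt, D. Spriano and A. Zalloum, Stable cylinders and fine structures for hyperbolic groups and curve graphs, preprint, 2025.

\bibitem[ST26]{ST} H. Sandhu and A. Thom, An example of a non-sofic hyperbolic group, arXiv:2610.24836.

\bibitem[Sch66]{Sch} W. M. Schmidt, On badly approximable numbers and certain games, \emph{Trans. Amer. Math. Soc.} 123 (1966), 178--199.

\bibitem[Sis13]{Sis} A. Sisto, Projections and relative hyperbolicity, \emph{Enseign. Math.} 59 (2013), 165--181.

\bibitem[Tao26]{Tao} B. Tao, Property QT of relatively hierarchically hyperbolic groups, \emph{Pacific J. Math.} 343 (2026), 231--260.

\end{thebibliography}
\end{document}
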